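\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=1.3in,right=1.3in,top=1in,bottom=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title{Hyperbolic mapping tori have conformal dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $F$ is an infinite hyperbolic group and $F\rtimes\Z$ is
hyperbolic, then the boundary of $F\rtimes\Z$ has conformal dimension two.
This includes all hyperbolic free-by-cyclic groups. Representing the monodromy
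by a map of a graph of groups reduces the problem to one about $2$-cycles.
Its solution also expresses the conformal dimension of a two-dimensional
hyperbolic group in terms of $\ell^q$-homology, and shows that one-ended
hyperbolic one-relator groups have conformal dimension at most two.
\end{abstract}

The (Ahlfors regular) \emph{conformal dimension} $\Confdim(\partial G)$ of a
hyperbolic group $G$ is the infimum of the dimensions of the Ahlfors regular
metrics on $\partial G$ that are quasisymmetric to a visual metric. This
quasi-isometry invariant goes back to Pansu \cite{Pansu}. Its value is known in
few cases, chiefly rank one lattices, lattices in Fuchsian buildings
\cite{BourdonBuildings}, and groups assembled from these over elementary
subgroups \cite{CarrascoMackay}.

If $F$ is a closed surface group and $F\rtimes\Z$ is hyperbolic, then by
Thurston's theorem \cite{Thurston} the boundary is a round sphere, of conformal
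dimension two. If $F$ is free there is no model geometry. The boundary is
typically a Menger curve \cite{KapovichKleiner,AHS}, so conformal dimension is
the natural invariant with which to try to tell these groups apart, and one
might expect it to vary with the stretch factors of the monodromy. It does not.

\begin{THM}[Mapping tori]\label{main}
Suppose $G=\langle F,\tau\mid \tau^{-1}g\tau=\Phi(g),\ g\in F\rangle$ is
hyperbolic, where either
\begin{enumerate}
\item $F$ is an infinite hyperbolic group and $\Phi$ is an automorphism, or
\item $F$ is a nontrivial free group of finite rank and $\Phi$ is an injective
endomorphism.
\end{enumerate}
Then $\Confdim(\partial G)=2$.
\end{THM}

The same argument gives a general formula. Throughout, $s'=s/(s-1)$.

\begin{THM}[Two-dimensional groups]\label{formula}
Suppose a one-ended hyperbolic group $G$ acts properly and cocompactly on a
contractible combinatorial $2$-complex $X$. Then
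\[
\Confdim(\partial G)=\inf\{s>1 : X\text{ has no nonzero $2$-cycle with
coefficients in }\ell^{s'}\}.
\]
In particular, if $b_2^{(2)}(G)=0$, then $\Confdim(\partial G)\le2$.
\end{THM}

\begin{COR}\label{onerelator}
A one-ended hyperbolic one-relator group has conformal dimension at most $2$.
Equality holds if it is torsion-free and the presentation has two generators.
\end{COR}

The upper bounds on conformal dimension are the new part of these statements.
The lower bound in Theorem~\ref{main} follows from theorems of L\"uck \cite{Luck}
and Bourdon--Pajot \cite{BourdonPajot}, and the lower bound in
Theorem~\ref{formula} is a case of a vanishing theorem of Bourdon
\cite{BourdonLp}. We know of no earlier upper bound that is uniform over
free-by-cyclic or one-relator groups. The closest results we know are those of
Bourdon--Kleiner \cite{BourdonKleiner}, who characterize conformal dimension by
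separation properties of $\ell^p$-cohomology in degree one, of L\'opez Neumann
\cite{LopezNeumann}, who relates it to top-degree $\ell^p$-cohomology for
buildings, and of Mackay \cite{Mackay}, who shows that a random few-relator group
has conformal dimension $2+o(1)$. For two generators and one relator,
Corollary~\ref{onerelator} removes both the randomness and the error term. We do
not decide when the infimum defining conformal dimension is attained.

In Section~\ref{maps} we use Lyman's description \cite{Lyman} of automorphisms by
twisted equivariant maps of Bass--Serre trees, or equivalently by maps of graphs
of groups. It hides the one-ended factors of $F$ in vertex spaces. What remains of
the mapping torus is two-dimensional and is governed by an equivariant transition
matrix. We need such a representative, but not the train track property. The
remainder of the proof is analytic, although its outline resembles the train track
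algorithm \cite{BestvinaHandel,Lyman}: we take a metric of nearly minimal
dimension and lower its exponent by local moves. Lowering dimension in the absence
of thick curve families is an idea of Keith--Laakso \cite{KeithLaakso}. The
difficulty here is that homology sees only closed curves, whereas conformal
dimension depends on all curves.

Section~\ref{maps} reduces Theorem~\ref{main} to Theorem~\ref{relative}, a relative
form of the upper bound in Theorem~\ref{formula}. Section~\ref{weights} shows that
a cycle spreads out as it approaches the boundary. Section~\ref{mass} contains the
main argument, and Section~\ref{modulus} converts its conclusion into a bound on
conformal dimension.

\section{Maps of graphs of groups and relative cycles}\label{maps}
In this section we state the result that the rest of the paper proves, and deduce
Theorem~\ref{main} from it.

\paragraph{Relative cycles.}
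Let $G$ be a one-ended hyperbolic group acting properly and cocompactly on a
contractible CW complex $X$ whose $2$-cells, or \emph{faces}, are attached along
edge paths. After subdividing, no edge is a loop. Let $\cM$ be a $G$-invariant,
possibly empty, family of pairwise disjoint connected subcomplexes, the
\emph{vertex spaces}, with one-ended quasiconvex stabilizers. A cell is
\emph{free} if it lies in no vertex space. We assume that free cells have
dimension at most two.

Chains have real coefficients and may have infinite support. A \emph{relative
cycle} is a chain on the free faces whose boundary vanishes on every free edge.

\begin{thm}\label{relative}
Let $1<s<\infty$. Suppose that $\Confdim(\partial\Stab M)<s$ for all $M\in\cM$,
and that no nonzero relative cycle belongs to $\ell^{s'}$. Then
$\Confdim(\partial G)\le s$.
\end{thm}

\paragraph{The equivariant transition matrix.}
Let $F=S_1*\dots*S_m*F_n$, where the $S_i$ are fundamental groups of closed
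hyperbolic surfaces $\Sigma_i$. Let $\Phi$ be an injective endomorphism taking each
$S_i$ onto a conjugate of itself. Realize $F$ by the \emph{thistle} of
\cite{Lyman}. This graph of groups has trivial edge groups and a central vertex
with trivial group, which carries $n$ loops and is joined by an edge to a vertex
with group $S_i$ for each $i$. Let $T$ be the Bass--Serre tree and $\star$ a lift of
the central vertex.

Define $\tilde f\colon T\to T$ by sending $g\star$ to $\Phi(g)\star$, the vertex
with nontrivial stabilizer $S$ to the vertex with stabilizer $\Phi(S)$, and edges
to tight paths. Then $\tilde f(gx)=\Phi(g)\tilde f(x)$. As in
\cite[Section 1]{Lyman}, $\tilde f$ projects to a map of graphs of groups. This map
is realized by a cellular self-map $f$ of the graph of spaces, which preserves each
$\Sigma_i$ and sends edges to edge paths.

The mapping torus of $f$ is aspherical, with fundamental group $G$ presented as in
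Theorem~\ref{main}. Let $X$ be its universal cover, and let $\cM$ consist of the
components of the preimages of the mapping tori of the $f|_{\Sigma_i}$. The free
faces are the lifts of $e\times[0,1]$ for $e$ in the edge set $E$ of the thistle.
Choose a lift $\tilde e\subset T$ of each $e$, and put
\[ J_{ee'}=\sum\pm\tau g\in\Z G, \]
with one term for each occurrence of an edge $g\tilde e'$ in $\tilde f(\tilde e)$,
the sign recording its orientation. Counting terms gives the usual transition
matrix. A chain on the free faces is a row vector $C$ of functions on $G$, and the
coefficients of its boundary on the lifts of the edges $e\times\{0\}$ are, up to
sign, $C(I-J)$. For free groups this operator is studied by Clay \cite{Clay}.

\begin{ex}
For the atoroidal automorphism $a\mapsto b$, $b\mapsto c$, $c\mapsto ab$ of $F_3$,
the thistle is a rose, $\cM$ is empty, and
\[ J=\begin{pmatrix}0&\tau&0\\0&0&\tau\\ \tau&\tau a&0\end{pmatrix}. \]
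Here $G=\langle a,\tau\mid\tau^{-3}a\tau^3=a\tau^{-1}a\tau\rangle$, so both
Theorem~\ref{main} and Corollary~\ref{onerelator} apply.
\end{ex}

\begin{lem}[cf.\ \cite{Luck}]\label{nocycles}
In this complex $X$, no nonzero relative cycle belongs to $\ell^2$.
\end{lem}

\begin{proof}
Let $N=\{C\in\ell^2(G)^E : C=CJ\}$. Define $h\colon G\to\Z$ by $h(F)=0$ and
$h(\tau)=1$, and put $G_j=h^{-1}(j\Z)$. If $C\in N$ vanishes on $h^{-1}(i)$, then
it vanishes on $h^{-1}(i+1)$. So restriction $N\to\ell^2(G_j)^E$ is injective, and
the von Neumann dimensions satisfy $j\dim_GN=\dim_{G_j}N\le|E|$ for all $j\ge1$.
Hence $N=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{relative}]
In the first case $F$ has a characteristic finite index subgroup that is a free
product of closed surface groups and a free group \cite[Proposition 5.2]{DKM}.
Replacing $F$ by this subgroup and $\Phi$ by a power replaces $G$ by a finite index
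subgroup. So in both cases we may assume that $F$ and $\Phi$ are as above.

The $\ell^2$-Betti numbers of a mapping torus of a finite complex vanish
\cite{Luck}, so $b_1^{(2)}(G)=0$. As $G$ is not virtually cyclic, it is one-ended.
The first $\ell^p$-cohomology of $G$ is nonzero for $p>\Confdim(\partial G)$
\cite{BourdonPajot}, and it is reduced because $G$ is nonamenable. Thus
$\Confdim(\partial G)\ge2$.

The stabilizers $S_i\rtimes\Z$ of the vertex spaces are quasiconvex \cite[proof of
Theorem 4.2]{DKM}. They are closed hyperbolic $3$-manifold groups \cite{Thurston},
so they have conformal dimension $2$. For $s>2$ we have $\ell^{s'}\subset\ell^2$,
so by Lemma~\ref{nocycles}, Theorem~\ref{relative} applies for every $s>2$.
\end{proof}

\section{Weights and cones}\label{weights}
This section supplies the geometric estimates, leading up to Lemma~\ref{descent}.
Let $G$, $X$ and $\cM$ be as at the start of Section~\ref{maps}, and put
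$Q=\Confdim(\partial G)$. Fix $p>Q$, and fix $s>1$ exceeding
$\Confdim(\partial\Stab M)$ for all $M\in\cM$.

Let $V$ be the vertex set of $X$, with the edge path metric $|x-y|$. Fix $v\in V$
and write $|x|=|x-v|$. Gromov products satisfy
$(x\cdot z)_o\ge\min\{(x\cdot y)_o,(y\cdot z)_o\}-\delta$, and $(x\cdot y)_o$ is
the distance from $o$ to a geodesic $[x,y]$ up to bounded error. The symbols
$\lesssim$ and $\asymp$ and the word ``bounded'' refer to constants that do not
depend on the vertices or chains under discussion, nor on the scale $\lambda$
introduced below.

\paragraph{Kernels.}
A \emph{kernel} is a $G$-invariant function $U\colon V\times V\to[0,\infty]$. Put
$\|U\|=\sup_x\sum_yU(x,y)$. Since the action is proper and cocompact, we have the
\emph{mass transport principle} $\|U\|\asymp\sup_y\sum_xU(x,y)$: both sides are
comparable to the sum of $U$ over orbits of pairs. A positive kernel is bounded
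below on pairs at bounded distance.

\begin{lem}[cf.\ \cite{BourdonPajot,Carrasco}]\label{r}
There are a positive kernel $r$ and constants $\kappa,\beta>0$ such that
\begin{enumerate}
\item[(a)] $\|r^p\|<\infty$;
\item[(b)] $r(o,y)\ge\kappa\,r(o,x)$ if $x$ and $y$ are adjacent;
\item[(c)] $r(o,y)\lesssim e^{-\beta|x-y|}r(o,x)$ if $x$ lies on a geodesic $[o,y]$;
\item[(d)] for each $H$ there is $c_H>0$ such that $\sum_{z\in\pi}r(o,z)\ge c_H$
for every edge path $\pi$ whose endpoints satisfy $(x\cdot y)_o\le H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varrho(\xi,\xi')\asymp e^{-\epsilon(\xi\cdot\xi')_v}$ be a visual metric, and
let $d$ be a quasisymmetric Ahlfors regular metric of dimension $p_0<p$. For
$x\in V$ choose a ray from $v$ passing within bounded distance of $x$, with endpoint
$\xi_x$. Let $r_0(x)$ be the $d$-diameter of the $\varrho$-ball of radius
$e^{-\epsilon|x|}$ about $\xi_x$.

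A quasisymmetry between connected spaces has power-law distortion
\cite[Chapter 11]{Heinonen}. This gives (b) and (c) for $r_0$ with $o=v$, and gives
$d(\xi_x,\xi_y)\lesssim r_0(x)$ for adjacent $x,y$. The balls with $|x|=n$ have
bounded overlap, and each contains a $d$-ball of radius $\asymp r_0(x)$. Hence
$\sum_{|x|=n}r_0(x)^{p_0}\lesssim1$, and (c) gives $\sum_xr_0(x)^p<\infty$. For (d),
if $x$ and $y$ are far from $v$ in terms of $H$, then $d(\xi_x,\xi_y)$ is bounded
below and we apply the triangle inequality. Otherwise $r_0(x)$ or $r_0(y)$ is itself
bounded below.

Finally, choose $D$ such that the orbit of $v$ is $D$-dense, and let $r(o,x)$ be the
maximum of $r_0(g^{-1}x)$ over the boundedly many $g\in G$ with $|gv-o|\le D$.
\end{proof}

\begin{lem}\label{k}
There is a positive kernel $k$ with $\|k^s\|<\infty$, decaying exponentially with
distance, such that $k(x,y)\asymp k(x',y)$ for adjacent $x,x'$, and such that (d)
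holds for $k$ whenever $\pi$ lies in a single vertex space.
\end{lem}

\begin{proof}
Apply Lemma~\ref{r} with exponent $s$ to the action of $\Stab M$ on the
$1$-skeleton of $M$, for one $M$ in each of the finitely many orbits. This gives a
kernel $k_0$ supported on pairs in a common vertex space. Add $1$ to its diagonal
entries, and put $k(o,y)=\sum_x\theta^{|o-x|}k_0(x,y)$, with $\theta>0$ small in
terms of the valence of $X$. Only the last claim needs comment. If $y,y'\in M$ and
$(y\cdot y')_o\le H$, then by quasiconvexity a geodesic of $M$ from $y$ to $y'$
contains a vertex $x$ with $|o-x|$ bounded in terms of $H$. Now use (d) for
$k_0(x,\cdot)$.
\end{proof}

\paragraph{Winding numbers.}
Let $\sigma$ be a free face and $\ell$ a finite $1$-cycle. The \emph{winding number}
$W_\sigma(\ell)$ is the coefficient of $\sigma$ in a finite $2$-chain with boundary
$\ell$. It is well defined because two such chains differ by the boundary of a
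$3$-chain, which lies in the vertex spaces. It is an integer if $\ell$ is an edge
loop.

A geodesic triangle, being thin, can be cut into loops of bounded length of which
boundedly many come near any one vertex. These loops fall into finitely many
orbits. So $W_\sigma$ is bounded on geodesic triangles, and vanishes on those far
from $\sigma$. Fix $H$ so large that, when $o$ is a vertex of $\sigma$, the function
$W_\sigma$ vanishes on each geodesic triangle whose corners have pairwise Gromov
products at $o$ at least $H-1-\delta$. Put $R_0=H+2\delta+2$ and $R_1=R_0+\delta$.

\paragraph{Cones and successors.}
The \emph{cone} of width $a$ at $x$ is
\[ \Omega_a(x)=\{y\in V:(v\cdot y)_x\le a\}=\{y\in V:(x\cdot y)_v\ge|x|-a\}. \]
The triangle inequality gives
\begin{equation}\label{nest}
y\in\Omega_a(x),\ z\in\Omega_b(y)\quad\Longrightarrow\quad
z\in\Omega_{a+b}(x)\ \text{ and }\ (x\cdot z)_y\le a+b.
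\end{equation}
For small $\lambda>0$, the \emph{successors} of $o$ at scale $\lambda$ form the set
\[ \cS_\lambda(o)=\{x\in\Omega_{R_0}(o):\kappa\lambda\le r(o,x)<\lambda\}. \]
By (b) and (c), successors satisfy $|x-o|\asymp\log(1/\lambda)$. Also by (c),
\begin{equation}\label{once}
\text{on a geodesic from $o$, the vertices with $r(o,\cdot)\asymp\lambda$ have
bounded diameter.}
\end{equation}

\begin{lem}\label{cones}
Fix $a$. For all sufficiently small $\lambda$, the cones $\Omega_a(x)$ with
$x\in\cS_\lambda(o)$ lie in $\Omega_{R_1}(o)$, and their overlap is bounded
independently of $\lambda$ and $o$.
\end{lem}

\begin{proof}
Let $y\in\Omega_a(x)$. Since $|x|\ge|o|+|x-o|-2R_0$, for small $\lambda$ we have
$(x\cdot y)_v\ge|o|$. Together with $(o\cdot x)_v\ge|o|-R_0$ this gives
$y\in\Omega_{R_1}(o)$. By \eqref{nest}, $x$ lies within bounded distance of $[o,y]$.
So (b) and \eqref{once} leave boundedly many possibilities for $x$ once $y$ is
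given.
\end{proof}

\paragraph{Descent.}
Given a $2$-chain $C$, let $\nu(x)$ be the maximum of $|C(\sigma)|$ over all faces
$\sigma$ at $x$, and let $\mu(x)$ be the maximum over free faces at $x$. An empty
maximum is zero. For a constant $K$ to be chosen in the next proof, put
\[ \tilde\mu(x)=\sum_{y\in\Omega_K(x)}k(x,y)\mu(y). \]

\begin{lem}\label{descent}
There are $K,c>0$ such that for each sufficiently small $\lambda$ there is
$n_\lambda$ with the following property. Suppose that $\sum_yk(v,y)\nu(y)<\infty$
and that $\partial C$ vanishes within distance $n_\lambda$ of $\Omega_{R_0}(o)$.
Then for every set $E$ of at most $c/\lambda$ vertices,
\[ \sum_{x\in\cS_\lambda(o)\setminus E}\tilde\mu(x)\gtrsim\frac{\mu(o)}{\lambda}. \]
\end{lem}

\begin{proof}
Call an edge path \emph{low} if $r(o,\cdot)<\lambda$ at all of its vertices, and
each of its free edges lies on a face having a vertex with $r(o,\cdot)\ge\lambda$.
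For an edge path $\pi$ put
\[
L(\pi)=\sum_{x\in\cS_\lambda(o)\setminus E}\ \
\sum_{z\in\pi\cap\Omega_{R_0}(o)\cap\Omega_K(x)}k(x,z).
\]

\emph{Step 1: if $\pi\subset\Omega_{R_0}(o)$ is low and its endpoints have Gromov
product at most $H+2\delta$ at $o$, then $L(\pi)\gtrsim1/\lambda$.}
For $y\in\pi$ let $\bar y$ be the first vertex of a geodesic $[o,y]$ with
$r(o,\bar y)<\lambda$. Both $(v\cdot\bar y)_o$ and $(v\cdot y)_{\bar y}$ are at most
$(v\cdot y)_o$, so $\bar y\in\cS_\lambda(o)$ and $y\in\Omega_{R_0}(\bar y)$.

By (b) and \eqref{once}, if $\bar y$ is within bounded distance of $[o,y']$, then
$|\bar y-\bar y'|$ is bounded. This applies when $y$ and $y'$ are adjacent. It also
shows, since triangles are thin, that there is a constant $D$ such that
$(y\cdot y')_{\bar y}$ is bounded whenever $|\bar y-\bar y'|\ge D$.

Let $P=\{\bar y:y\in\pi\}$. Erase loops from the sequence of points $\bar y$ and
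join consecutive points by geodesics. We obtain a path with $\lesssim|P|$ vertices,
all with $r(o,\cdot)\lesssim\lambda$, whose endpoints have Gromov product at most
$H+2\delta$ at $o$. By (d), $|P|\ge2c/\lambda$ for some constant $c>0$.

Let $x=\bar y\in P$. For small $\lambda$ the set $P$ is not contained in the
$D$-ball about $x$. So we may follow $\pi$ from $y$, in one of the two directions,
to the first vertex $y'$ with $|\bar y'-x|\ge D$. Call this subpath $\pi_x$. Each
$z\in\pi_x$ has $|\bar z-x|$ bounded, so $\pi_x\subset\Omega_K(x)$ for a suitable
constant $K$. If some $z\in\pi_x$ is an endpoint of a free edge of $\pi_x$, then
$r(o,z)\asymp\lambda$, so $|z-x|$ is bounded by \eqref{once} and $k(x,z)\gtrsim1$.
Otherwise $\pi_x$ lies in one vertex space, and $\sum_{z\in\pi_x}k(x,z)\gtrsim1$ by
Lemma~\ref{k}. Thus $L(\pi)\gtrsim|P\setminus E|\ge c/\lambda$.

\emph{Step 2: if $\sigma$ is a free face at $o$ and $\ell$ is a low simple loop, then
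$|W_\sigma(\ell)|\lesssim\lambda L(\ell)$.}
For small $\lambda$ the loop is far from $o$. Cut it into consecutive pieces, ending
a piece that starts at $x$ at the first vertex $y$ with $(x\cdot y)_o<H$. Say there
are $h$ complete pieces and a remainder. By the choice of $H$, replacing each piece
and the remainder by a geodesic does not change $W_\sigma$. The resulting polygon is
a sum of at most $h$ geodesic triangles, so $|W_\sigma(\ell)|\lesssim h$.

One endpoint $x$ of a complete piece satisfies $(v\cdot x)_o\le H+\delta$. Follow the
piece from $x$ for as long as it stays in $\Omega_{R_0}(o)$, arriving at $z$. Either
$z$ is the other endpoint or $(v\cdot z)_o>R_0-1$. In both cases
$(x\cdot z)_o\le H+2\delta$. So each complete piece contains a path as in Step 1.
As $\ell$ is simple, $L(\ell)\gtrsim h/\lambda$.

\emph{Step 3: conclusion.}
We may assume $\mu(o)=|C(\sigma)|>0$ for a free face $\sigma$ at $o$. Choose
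$n_\lambda$ so that $r(o,y)<\lambda$ whenever $|y-o|\ge n_\lambda-1$, and let
$n>n_\lambda$. Let $C_n$ be the restriction of $C$ to the free faces having a vertex
with $r(o,\cdot)\ge\lambda$, together with the non-free faces having a vertex within
distance $n$ of $o$. This chain is finite, and $W_\sigma(\partial C_n)=C(\sigma)$.

An edge in the support of $\partial C_n$ lies in the support of $\partial C$ or on an
omitted face, so $r(o,\cdot)<\lambda$ at its endpoints. It also lies on a retained
face, which is free if the edge is free. So paths in the support of $\partial C_n$
are low. On an edge at $z\in\Omega_{R_0}(o)$ we have
$\partial C_n=-\partial(C-C_n)$, so the coefficient there is
$\lesssim\mu_n(z)$, where $\mu_n(z)=\mu(z)$ if $|z-o|\le n$ and $\mu_n(z)=\nu(z)$
otherwise.

Write $\partial C_n=\sum a_i\ell_i$ with $a_i>0$, where the $\ell_i$ are simple loops
and no cancellation occurs. Then
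\[
\mu(o)\le\sum_ia_i|W_\sigma(\ell_i)|\lesssim\lambda\sum_ia_iL(\ell_i)
\lesssim\lambda\sum_{x\in\cS_\lambda(o)\setminus E}\ \sum_{z\in\Omega_K(x)}k(x,z)\mu_n(z).
\]
The set $\cS_\lambda(o)$ is finite and each $\sum_zk(x,z)\nu(z)$ converges, so the
lemma follows on letting $n\to\infty$.
\end{proof}

\section{Chains of finite mass}\label{mass}
Assume now the hypotheses of Theorem~\ref{relative}, and suppose for a contradiction
that $Q>s$. Our goal in this section is the following proposition.

\begin{prop}\label{infinite}
There are $t\in(s,Q)$ and a positive kernel $U$, with $\|U\|\le1$ and
$U(x,z)\gtrsim U(x,y)U(y,z)$, such that
\[ \sum_yU(v,y)^{1/t}\,\nu(y)=\infty \]
for every integer $2$-chain $C$ whose boundary is a bi-infinite quasigeodesic edge
path.
\end{prop}

By the inequality for $U$, the conclusion does not depend on the vertex $v$. Choose
$s<t<Q<p$, with $t$ and $p$ so close to $Q$ that
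\begin{equation}\label{exponents}
\frac pt<1+\frac{\alpha}{2s},\qquad\text{where}\quad
\alpha=\frac12\Bigl(1-\frac st\Bigr).
\end{equation}
We use the results of Section~\ref{weights} for these values of $p$ and $s$.

\paragraph{Construction of the kernel.}
The hypothesis on cycles enters only through the next lemma.

\begin{lem}\label{eta}
There is a kernel $\eta$ with $\|\eta^s\|<\infty$ and the following property. For
each $N$ there is $n$ such that $\sum_y\eta(o,y)\mu(y)\ge N\mu(o)$ whenever
$\partial C$ vanishes within distance $n$ of $o$.
\end{lem}

\begin{proof}
Consider the coboundaries $d\omega$ of finitely supported cochains $\omega$ on the
free edges, as a subspace of $\ell^s$ of the free faces. Its annihilator is the space
of $\ell^{s'}$ relative cycles, so it is dense. For each $\sigma$ in a finite set of
orbit representatives of free faces, and each $i\ge1$, choose $\omega$ so that
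$\phi_{\sigma,i}=1_\sigma-d\omega$ has $\ell^s$ norm at most $2^{-i}$. If $\partial C$
vanishes on the support of $g\omega$, then
$C(g\sigma)=\langle g\phi_{\sigma,i},C\rangle$. Put
\[
\eta_i(o,y)=\sum_\sigma\ \sum_{g\,:\,o\in g\sigma}\ \sum_{\sigma'\ni y}
|\phi_{\sigma,i}(g^{-1}\sigma')|.
\]
Then $\|\eta_i^s\|^{1/s}\lesssim2^{-i}$. Also $\sum_y\eta_i(o,y)\mu(y)\ge\mu(o)$ when
$o$ is far enough from the support of $\partial C$ in terms of $i$. Take
$\eta=\sum_i\eta_i$.
\end{proof}

For a kernel $U$, define
\[
(U\circ U)(x,z)=\sum_yU(x,y)U(y,z),\qquad
\mathcal LU(o,y)=\sum_{x\,:\,(x\cdot y)_o\le R_1}\frac{U(x,y)}{(1+|x-o|)^2}.
\]
Clearly $\|U\circ U\|\le\|U\|^2$. Mass transport in the pair $(o,x)$ gives
\[
\|\mathcal LU\|\lesssim\sup_x\sum_yU(x,y)\sum_{o\,:\,(x\cdot y)_o\le R_1}(1+|x-o|)^{-2}
\lesssim\|U\|,
\]
because the vertices $o$ in the last sum lie within bounded distance of $[x,y]$.
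So for small $\varepsilon>0$ the monotone map
\[ U\longmapsto\varepsilon\,(r^p+k^s+\eta^s+U\circ U+\mathcal LU) \]
preserves the condition $\|U\|\le1$. Iterate it starting from $0$, and let $U$ be
the increasing limit. Then $\|U\|\le1$ and
\begin{equation}\label{U}
U\gtrsim r^p+k^s+\eta^s,\qquad U(x,z)\gtrsim U(x,y)U(y,z),\qquad U\gtrsim\mathcal LU.
\end{equation}
Put $u=U^{1/s}$ and $w=U^{1/t}$, so that $k\lesssim u\le w\le1$.

For the rest of the section, suppose that $C$ is an integer chain, that
$\partial C=\gamma$ is a bi-infinite quasigeodesic, and that
$\sum_yw(v,y)\nu(y)<\infty$. In particular $\sum_yk(v,y)\nu(y)<\infty$. Put $R=2R_1$.

\begin{lem}\label{start}
There are vertices $x_0$ with $\mu(x_0)>0$ for which $\Omega_R(x_0)$ is arbitrarily
far from $\gamma$.
\end{lem}

\begin{proof}
In this proof constants may depend on $\gamma$. Let $\xi_-$ and $\xi_+$ be its
endpoints. For large $j$, let $\gamma_j$ be the part of $\gamma$ between its first
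and last visits to the $j$-ball about $v$. Let $C_j$ be the restriction of $C$ to
the faces meeting this ball. The chain $\gamma_j-\partial C_j$ is supported within
bounded distance of the $j$-sphere and has the same boundary as $\gamma_j$. So its
support contains a path joining the ends of $\gamma_j$.

Along this path $(x\cdot\xi_-)_v$ passes in bounded steps from a value that tends to
infinity with $j$ to a bounded value. Choose a subpath $\pi_j$ on which it stays
between two fixed constants much larger than $(\xi_-\cdot\xi_+)_v+\delta$, and at
whose ends its values differ by much more than $\delta$. By hyperbolicity, both
$(x\cdot\xi_\pm)_v$ are bounded on $\pi_j$, and so is the Gromov product at $v$ of the
ends of $\pi_j$. It follows that for $x\in\pi_j$ the distance from $\Omega_R(x)$ to
$\gamma$ tends to infinity with $j$. In particular, for large $j$ each edge of
$\pi_j$ lies on a face where $C\neq0$, so $\nu\ge1$ on $\pi_j$.

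Suppose $\mu$ vanishes on $\pi_j$ for all large $j$. Then these faces are not free,
so $\pi_j$ lies in one vertex space. Lemma~\ref{k} gives
$\sum_{y\in\pi_j}k(v,y)\nu(y)\gtrsim1$ for all large $j$, contradicting the
convergence of $\sum_yk(v,y)\nu(y)$.
\end{proof}

\paragraph{A minimal vertex.}
For $x\in V$ define
\[
A(x)=\!\!\sum_{y\in\Omega_R(x)}\!\!w(x,y)\mu(y),\quad
A^+(x)=\!\!\sum_{y\in\Omega_{R+K}(x)}\!\!\!w(x,y)\mu(y),\quad
B(x)=\sum_{y\in V}u(x,y)\mu(y).
\]
By \eqref{U} these sums are finite, and
\begin{equation}\label{compare}
B(x)\lesssim\frac{B(o)}{u(o,x)},\qquad
w(o,x)A^+(x)\lesssim\sum_{y\in\Omega_{R+K}(x)}w(o,y)\mu(y).
\end{equation}
The second inequality also holds with $A$ and $\Omega_R$ in place of $A^+$ and
$\Omega_{R+K}$.

We will nearly minimize $AB^\alpha/\mu$. At a minimizer $o$, the part of $B(o)$ that
comes from the cone at $o$ turns out to be $\lesssim\mu(o)$. By Lemma~\ref{eta},
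almost all of $B(o)$ therefore comes from behind $o$. Passing to a suitable successor
then decreases $B^\alpha$ by more than it increases $A/\mu$.

\begin{proof}[Proof of Proposition~\ref{infinite}]
Put $R'=R+K+\delta$, and let $\omega_0$ be the overlap bound of Lemma~\ref{cones} for
$a=R'$. Fix $\lambda_0$ so small that Lemmas~\ref{cones} and~\ref{descent} apply to
all $\lambda\le\lambda_0$, and that $c/\lambda_0\ge2\omega_0$. Implied constants may
depend on $\lambda_0$.

Let $\lambda\le\lambda_0$ be small. By Lemma~\ref{start}, choose $x_0$ with
$\mu(x_0)>0$ and with $\Omega_R(x_0)$ at distance greater than $n_\lambda$ and
$n_{\lambda_0}$ from $\gamma$. By Lemma~\ref{eta} and $u\gtrsim\eta$ we may also
arrange that
\begin{equation}\label{large}
B(x)\ge\lambda^{-p/s-1/(2s)}\mu(x)\qquad\text{for all }x\in\Omega_R(x_0).
\end{equation}
Let
\[
m=\inf\bigl\{A(x)B(x)^\alpha/\mu(x) : \mu(x)>0,\ \Omega_R(x)\subset\Omega_R(x_0)\bigr\}.
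\]
We have $A(x)\gtrsim\mu(x)$ and $B(x)\gtrsim\mu(x)$, and $\mu$ takes integer values.
Hence $0<m<\infty$. Choose a vertex $o$ in this set with
\begin{equation}\label{min}
A(o)B(o)^\alpha\le2m\,\mu(o).
\end{equation}
No implied constant below depends on $\lambda$, $x_0$, $m$ or $o$.

\emph{Step 1: if $\Omega_{R+K}(x)\subset\Omega_R(x_0)$, then}
\begin{equation}\label{tilde}
m\,\tilde\mu(x)\lesssim A^+(x)B(x)^\alpha.
\end{equation}
For $y\in\Omega_K(x)$ we have $\Omega_R(y)\subset\Omega_{R+K}(x)$, so
$m\mu(y)\le A(y)B(y)^\alpha$. Now use \eqref{compare}, the inequalities $u\gtrsim k$
and $w\gtrsim k^{s/t}$, and the identity $1-\alpha-s/t=\alpha$. They give
\[
m\,k(x,y)\mu(y)\lesssim B(x)^\alpha\,k(x,y)^\alpha\sum_{z\in\Omega_R(y)}w(x,z)\mu(z).
\]
Sum over $y$. By \eqref{nest}, the vertices $y$ contributing to a given $z$ lie within
bounded distance of $[x,z]$. Since $k$ decays exponentially, the sum of
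$k(x,y)^\alpha$ over them is bounded. This proves \eqref{tilde}.

\emph{Step 2: we have}
\begin{equation}\label{ahead}
\sum_{y\in\Omega_{R_1}(o)}u(o,y)\mu(y)\lesssim\mu(o).
\end{equation}
Fix $j\ge0$ and let $Y=\{y\in\Omega_{R_1}(o):2^{-j-1}<u(o,y)\le2^{-j}\}$, so that
$|Y|\le2^{s(j+1)}$. For $y\in Y$ put $N(y)=|Y\cap\Omega_{R_1}(y)|\ge1$. Each
$x\in\cS_{\lambda_0}(y)$ is at bounded distance from $y$ and satisfies
$\Omega_{R'}(x)\subset\Omega_{R_1}(y)\subset\Omega_R(o)$. Imitating the heavy path
decomposition of a tree \cite{SleatorTarjan}, call the pair $(y,x)$ \emph{light} if
$|Y\cap\Omega_{R'}(x)|\le N(y)/2$. For each $y$, at most $2\omega_0$ pairs are not
light. So Lemma~\ref{descent}, applied at each $y\in Y$, gives
\begin{equation}\label{light}
\sum_{y\in Y}\mu(y)\lesssim\sum_{(y,x)\text{ light}}\tilde\mu(x).
\end{equation}

We claim that each vertex $z$ lies in $\Omega_{R+K}(x)$ for $\lesssim1+j$ light pairs
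$(y,x)$. Take a constant $D\ge|x-y|+R_1+\delta$, valid for all pairs. Suppose $(y,x)$
and $(y',x')$ are two of the pairs being counted, with $|y'|\ge|y|+D$. Since
$z\in\Omega_{R_1}(y')$, each $z'\in\Omega_{R_1}(y')$ has
$(z\cdot z')_v\ge|y'|-R_1-\delta\ge|x|$, and so lies in $\Omega_{R'}(x)$. Therefore
$N(y')\le N(y)/2$. It follows that $|y|$ takes $\lesssim1+\log|Y|\lesssim1+j$ values.
Each value occurs for boundedly many pairs, because $y$ is within bounded distance of
$[v,z]$. This proves the claim.

For all pairs we have $u(o,x)\gtrsim2^{-j}$ and $w(o,x)\gtrsim2^{-js/t}$. Combining
\eqref{light}, \eqref{tilde}, \eqref{compare} and the claim, we obtain
\[
m\sum_{y\in Y}\mu(y)\lesssim2^{j\alpha}B(o)^\alpha\!\!\sum_{(y,x)\text{ light}}\!\!A^+(x)
\lesssim(1+j)\,2^{j(\alpha+s/t)}A(o)B(o)^\alpha.
\]
By \eqref{min}, then, $\sum_{y\in Y}u(o,y)\mu(y)\lesssim(1+j)2^{-j\alpha}\mu(o)$.
Summing over $j$ proves \eqref{ahead}.

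\emph{Step 3: all but $c/\lambda$ of the vertices $x\in\cS_\lambda(o)$ satisfy}
\begin{equation}\label{decay}
B(x)\lesssim\lambda^{1/(2s)}B(o).
\end{equation}
Write $B(x)=B_1(x)+B_2(x)$, where $B_1(x)$ collects the terms with
$y\in\Omega_{R_1}(o)$. Since $u(o,x)\gtrsim\lambda^{p/s}$, we have
$u(x,y)\lesssim\lambda^{-p/s}u(o,y)$. So \eqref{ahead} and \eqref{large} give
\[ B_1(x)\lesssim\lambda^{-p/s}\mu(o)\le\lambda^{1/(2s)}B(o). \]
If $y\notin\Omega_{R_1}(o)$, then $(v\cdot y)_o>R_0+\delta$ while $(v\cdot x)_o\le R_0$,
so $(x\cdot y)_o\le R_1$. For such $y$,
\[
\sum_{x\in\cS_\lambda(o)}U(x,y)\lesssim\log^2(1/\lambda)\,\mathcal LU(o,y)
\lesssim\log^2(1/\lambda)\,U(o,y).
\]
Minkowski's inequality now gives
\[
\Bigl(\sum_{x\in\cS_\lambda(o)}B_2(x)^s\Bigr)^{1/s}
\le\sum_{y\notin\Omega_{R_1}(o)}\Bigl(\sum_{x\in\cS_\lambda(o)}U(x,y)\Bigr)^{1/s}\mu(y)
\lesssim\log^{2/s}(1/\lambda)\,B(o).
\]
So the set $E$ of successors with $B_2(x)>\lambda^{1/(2s)}B(o)$ has size
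$\lesssim\lambda^{-1/2}\log^2(1/\lambda)$. This is at most $c/\lambda$ for small
$\lambda$.

\emph{Step 4: conclusion.}
For $x\in\cS_\lambda(o)$ we have $w(o,x)\gtrsim\lambda^{p/t}$. So \eqref{compare} and
Lemma~\ref{cones} give $\sum_{x\in\cS_\lambda(o)}A^+(x)\lesssim\lambda^{-p/t}A(o)$.
By Lemma~\ref{descent}, \eqref{tilde}, \eqref{decay} and \eqref{min},
\[
\frac{m\,\mu(o)}{\lambda}\lesssim\sum_{x\in\cS_\lambda(o)\setminus E}A^+(x)B(x)^\alpha
\lesssim\lambda^{\frac{\alpha}{2s}-\frac pt}A(o)B(o)^\alpha
\lesssim\lambda^{\frac{\alpha}{2s}-\frac pt}\,m\,\mu(o).
\]
Thus $1\lesssim\lambda^{1+\alpha/(2s)-p/t}$ for all small $\lambda$, which contradicts
\eqref{exponents}.
\end{proof}

\section{Combinatorial modulus}\label{modulus}
It remains to show that Proposition~\ref{infinite} forces $Q\le t$. The weight it
provides lives on all scales at once, and we must move it to a single scale.
Eriksson-Bique \cite{ErikssonBique} uses a similar passage between scales.

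\paragraph{The critical exponent.}
Fix a large constant $\Lambda$, and then a large $b\ge\max\{\Lambda,10\}$. Let
$Z_0\subset Z_1\subset\cdots$ be maximal $b^{-n}$-separated subsets of
$(\partial G,\varrho)$. An \emph{$N$-path} is a sequence of distinct points of $Z_N$
with consecutive distances at most $\Lambda b^{-N}$. It \emph{crosses} $(a,n)$, where
$a\in Z_n$, if it starts within $b^{-n}$ of $a$ and reaches distance $2b^{-n}$ from
$a$. Let $\Mod_q(a,n,N)$ be the least value of $\sum\rho^q$ over functions
$\rho\colon Z_N\to[0,\infty)$ whose sum along each $N$-path crossing $(a,n)$ is at
least $1$. Put
\[ \Mod_q(i)=\sup_{n\ge0,\ a\in Z_n}\Mod_q(a,n,n+i). \]
This is finite because $\partial G$ is doubling. We use the following theorem of
Carrasco Piaggio, found independently by Keith--Kleiner. It holds for all compact,
doubling, uniformly perfect spaces.

\begin{thm}[\cite{Carrasco}; see also \cite{Murugan}]\label{critical}
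If $\Mod_q(i)\to0$ as $i\to\infty$, then $\Confdim(\partial G)\le q$.
\end{thm}

\paragraph{The tree of subpaths.}
For $\xi\in\partial G$ choose a ray from $v$ to $\xi$, and let $\xi[i]$ be its vertex at
distance $\lfloor i\log b/\epsilon\rfloor$ from $v$. If
$\varrho(\xi,\xi')\lesssim b^{-i}$, then $|\xi[i]-\xi'[i]|$ is bounded. The map
$(a,i)\mapsto a[i]$ on pairs with $a\in Z_i$ is boundedly many-to-one.

Take an $N$-path crossing $(a,n)$, with $N>n$, and stop it when it first reaches
distance $2b^{-n}$ from $a$. Call it the \emph{interval} of level $n$. For $i\le N-2$,
subdivide each interval of level $i$ into \emph{children} of level $i+1$ as follows.
End a piece when it first reaches distance $b^{-i-1}$ from its starting point, begin
the next piece there, and attach the final remainder to the last complete piece. An
interval of level $i$ has diameter between $b^{-i}$ and $6b^{-i}$, so it has at least
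two children. For an interval $I$ of level $i$ starting at $\xi$, put $x_I=\xi[i]$.

\begin{lem}\label{treesum}
For each $L$ there is $j$ such that, whenever $N\ge n+j+3$, the intervals of levels
$n+1,\dots,n+j$ in any such path satisfy $\sum_Iw(a[n],x_I)\ge L$.
\end{lem}

\begin{proof}
For $I$ of level $i$ with endpoints $\xi,\xi'$, let $\pi_I$ be a geodesic from $\xi[i]$
to $\xi'[i]$. Form a loop from $\pi_I$, the two ray segments leading to $\xi[i+1]$ and
$\xi'[i+1]$, and the paths $\pi_{I'}$ of the children $I'$ of $I$. This loop lies
within bounded distance of $x_I$, and its length is $\lesssim$ the number of children.
Decompose it into simple loops, which fall into finitely many orbits. We see that it
bounds an integer chain supported within bounded distance of $x_I$, with coefficients
$\lesssim$ the number of children.

Let $C$ be the sum of these chains over levels $n,\dots,n+j-1$. Since $w$ changes by a
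bounded factor under bounded moves,
\[ \sum_yw(a[n],y)\nu(y)\lesssim\sum_Iw(a[n],x_I). \]
The boundary of $C$ has two parts. One consists of the paths $\pi_I$ of level $n+j$,
whose distance from $a[n]$ tends to infinity with $j$. The other consists of the path
$\pi_I$ of level $n$ and the two ray segments continuing from its ends to level $n+j$.
The endpoints of the interval of level $n$ are at distance $\asymp b^{-n}$, so this
second part is a uniform quasigeodesic passing within bounded distance of $a[n]$.

Suppose the lemma fails for some $L$ and all $j$. Translate the resulting chains and
pass to a subsequence so that $a[n]$ becomes a fixed vertex. The coefficients on each
face are then bounded, so a further subsequence converges pointwise to an integer
chain whose boundary is a bi-infinite quasigeodesic. By Fatou's lemma this chain
contradicts Proposition~\ref{infinite}.
\end{proof}

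\begin{proof}[Proof of Theorem~\ref{relative}]
Suppose $Q>s$, take $t$ and $U$ from Proposition~\ref{infinite}, and fix $q\in(t,Q)$.
Let $L$ be large, let $j$ be given by Lemma~\ref{treesum}, and let $N\ge n+j+3$.
Implied constants will not depend on $L$ or $j$. Consider an $N$-path crossing $(a,n)$,
and write $o=a[n]$.

For $h\ge0$ let $\mathcal I_h$ be the set of intervals of levels $n+1,\dots,n+j$ with
$2^{-h-1}<w(o,x_I)\le2^{-h}$. Then $\sum_h2^{-h}|\mathcal I_h|\ge L$. Since $t/q<1$,
some $h$ satisfies $2^{-ht/q}|\mathcal I_h|\gtrsim L$.

The members of $\mathcal I_h$ have at least $2|\mathcal I_h|$ children. Discard each
child that equals or contains a member of $\mathcal I_h$. A discarded child is
determined by any maximal member $I$ inside it, because its parent is the smallest
member properly containing $I$. So at least $|\mathcal I_h|$ children remain. None of
them properly contains another, since it would then contain the parent of that other
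child. Thus they meet only at endpoints, and
\begin{equation}\label{antichain}
\sum_{I\text{ remaining}}U(o,x_I)^{1/q}\gtrsim L.
\end{equation}
A remaining interval $I$ of level $i$ crosses a pair $(a',i+1)$, where $a'\in Z_{i+1}$
is nearest to its starting point. The distance $|x_I-a'[i+1]|$ is bounded.

Let $\rho_{a',n'}$ realize $\Mod_q(a',n',N)$, and define
\[
\rho=\max\bigl\{U(o,a'[n'])^{1/q}\rho_{a',n'} : n<n'\le n+j+2,\ a'\in Z_{n'}\bigr\}.
\]
This function does not depend on the path, and by \eqref{antichain} its sum along the
path is $\gtrsim L$. On the other hand, $\|U\|\le1$ gives
$\sum\rho^q\lesssim\max_{n'}\Mod_q(N-n')$. If $L$ is large enough, we conclude that
\[
\Mod_q(i)\le\tfrac12\max\{\Mod_q(i'):i-j-2\le i'<i\}\qquad\text{for all }i\ge j+3.
\]
Hence $\Mod_q(i)\to0$. Theorem~\ref{critical} gives $Q\le q$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formula}]
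Take $\cM$ empty. By Theorem~\ref{relative}, $Q$ is at most the stated infimum.
Conversely, $Q\ge1$ because $\partial G$ is connected. Let $Q<p<s$, and let $C$ be an
$\ell^{s'}$ cycle. By H\"older's inequality Lemma~\ref{descent} applies, and
$\tilde\mu(x)^{s'}\lesssim\sum_{y\in\Omega_K(x)}\mu(y)^{s'}$. Lemma~\ref{r}(a) gives
$|\cS_\lambda(o)|\lesssim\lambda^{-p}$. So by H\"older's inequality and
Lemma~\ref{cones},
\[
\mu(o)\lesssim\lambda\sum_{x\in\cS_\lambda(o)}\tilde\mu(x)
\lesssim\lambda^{1-p/s}\|\mu\|_{s'}.
\]
Letting $\lambda\to0$ shows that $C=0$. Finally, since $X$ has no $3$-cells,
$b_2^{(2)}(G)=0$ means exactly that $X$ has no nonzero $\ell^2$ cycle of dimension two.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{onerelator}]
A one-relator group acts properly and cocompactly on a contractible $2$-complex,
namely its Cayley complex with faces having the same boundary identified
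\cite{LyndonSchupp}. Dicks and Linnell \cite{DicksLinnell} show that $b_2^{(2)}(G)=0$
and $b_1^{(2)}(G)=\max\{-\chi(G),0\}$. So Theorem~\ref{formula} gives the upper bound.
In the torsion-free two-generator case $\chi(G)=0$, and the lower bound follows from
\cite{BourdonPajot} as in the proof of Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{DKM25}
\small
\bibitem[AHS21]{AHS} Y.~Algom-Kfir, A.~Hilion and E.~Stark. The visual boundary of
hyperbolic free-by-cyclic groups. \emph{Israel J. Math.} 244, 2021.
\bibitem[BH92]{BestvinaHandel} M.~Bestvina and M.~Handel. Train tracks and
automorphisms of free groups. \emph{Ann. of Math.} 135, 1992.
\bibitem[BK15]{BourdonKleiner} M.~Bourdon and B.~Kleiner. Some applications of
$\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces. \emph{Groups Geom. Dyn.}
9, 2015.
\bibitem[Bou97]{BourdonBuildings} M.~Bourdon. Immeubles hyperboliques, dimension
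conforme et rigidit\'e de Mostow. \emph{Geom. Funct. Anal.} 7, 1997.
\bibitem[Bou16]{BourdonLp} M.~Bourdon. Cohomologie et actions isom\'etriques propres
sur les espaces $L_p$. In \emph{Geometry, topology, and dynamics in negative curvature}.
Cambridge Univ. Press, 2016.
\bibitem[BP03]{BourdonPajot} M.~Bourdon and H.~Pajot. Cohomologie $\ell_p$ et espaces de
Besov. \emph{J. Reine Angew. Math.} 558, 2003.
\bibitem[Car13]{Carrasco} M.~Carrasco Piaggio. On the conformal gauge of a compact
metric space. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46, 2013.
\bibitem[Cla17]{Clay} M.~Clay. $\ell^2$-torsion of free-by-cyclic groups.
\emph{Q. J. Math.} 68, 2017.
\bibitem[CM22]{CarrascoMackay} M.~Carrasco and J.~M. Mackay. Conformal dimension of
hyperbolic groups that split over elementary subgroups. \emph{Invent. Math.} 227, 2022.
\bibitem[DKM]{DKM} F.~Dahmani, S.~Krishna M~S and J.~P. Mutanguha. Hyperbolic
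hyperbolic-by-cyclic groups are cubulable. arXiv:2306.15054.
\bibitem[DL07]{DicksLinnell} W.~Dicks and P.~A. Linnell. $L^2$-Betti numbers of
one-relator groups. \emph{Math. Ann.} 337, 2007.
\bibitem[EB24]{ErikssonBique} S.~Eriksson-Bique. Equality of different definitions of
conformal dimension for quasiself-similar and CLP spaces. \emph{Ann. Fenn. Math.} 49, 2024.
\bibitem[Hei01]{Heinonen} J.~Heinonen. \emph{Lectures on analysis on metric spaces}.
Springer, 2001.
\bibitem[KK00]{KapovichKleiner} M.~Kapovich and B.~Kleiner. Hyperbolic groups with
low-dimensional boundary. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 33, 2000.
\bibitem[KL04]{KeithLaakso} S.~Keith and T.~Laakso. Conformal Assouad dimension and
modulus. \emph{Geom. Funct. Anal.} 14, 2004.
\bibitem[LN]{LopezNeumann} A.~L\'opez Neumann. Top degree $\ell^p$-cohomology and
conformal dimension of buildings. Preprint.
\bibitem[LS77]{LyndonSchupp} R.~C. Lyndon and P.~E. Schupp. \emph{Combinatorial group
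theory}. Springer, 1977.
\bibitem[L\"uc94]{Luck} W.~L\"uck. $L^2$-Betti numbers of mapping tori and groups.
\emph{Topology} 33, 1994.
\bibitem[Lym22]{Lyman} R.~A. Lyman. Train track maps on graphs of groups.
\emph{Groups Geom. Dyn.} 16, 2022.
\bibitem[Mac16]{Mackay} J.~M. Mackay. Conformal dimension via subcomplexes for small
cancellation and random groups. \emph{Math. Ann.} 364, 2016.
\bibitem[Mur23]{Murugan} M.~Murugan. Conformal Assouad dimension as the critical
exponent for combinatorial modulus. \emph{Ann. Fenn. Math.} 48, 2023.
\bibitem[Pan89]{Pansu} P.~Pansu. Dimension conforme et sph\`ere \`a l'infini des
vari\'et\'es \`a courbure n\'egative. \emph{Ann. Acad. Sci. Fenn. Math.} 14, 1989.
\bibitem[ST83]{SleatorTarjan} D.~D. Sleator and R.~E. Tarjan. A data structure for
dynamic trees. \emph{J. Comput. System Sci.} 26, 1983.
\bibitem[Thu82]{Thurston} W.~P. Thurston. Three-dimensional manifolds, Kleinian groups
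and hyperbolic geometry. \emph{Bull. Amer. Math. Soc.} 6, 1982.
\end{thebibliography}
\end{document}
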